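\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumerate}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{defn}{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\tor}{\mathbb T^d_n}
\newcommand{\Sx}{\mathbb S}
\newcommand{\eps}{\epsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cW}{\mathcal W}
\newcommand{\be}{\mathbf e}
\newcommand{\one}{\mathbf 1}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\dis}{\mathrm{dis}}
\newcommand{\midd}{\mathrm{mid}}
\newcommand{\Potts}{\mathrm{Potts}}
\newcommand{\bydef}{\coloneqq}
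\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\comp}{comp}

\begin{document}

\title[The Potts model in high dimensions]{Sampling and counting for the Potts model in high dimensions, for all $q$ and all temperatures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
There is an absolute constant $d_0$ such that, for $d\ge d_0$ and every $q\ge3$, the $q$-state ferromagnetic Potts model on $(\Z/n\Z)^d$ has an FPRAS and a polynomial-time sampler at every temperature. This was previously known for $q\ge q_0(d)$, with $q_0(d)$ superexponential in $d$. The two results together cover all but finitely many pairs $(d,q)$. Our running time is uniform in the temperature, and the algorithms need no information about the critical point. In the same range of $d$ and $q$ we prove that the random cluster Glauber dynamics, started from the empty or the full edge set, equilibrates within the corresponding phase in polynomial time, even at criticality.

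The proof uses no cluster expansion. We use Gaussian domination to compare the model locally with mean-field theory, and deduce that two independent samples from one phase can be turned into each other by changes confined to regions with small boundary.
\end{abstract}

\maketitle

\section{Introduction}

Let $\tor=(V,E)$ be the nearest-neighbor graph on $(\Z/n\Z)^d$, where $n\ge3$, and put $N=n^d$. Given a coloring $\sigma\in[q]^V$, write $H(\sigma)$ for the number of edges whose endpoints have different colors. The \emph{ferromagnetic Potts model} at inverse temperature $\beta\ge0$ and its partition function are
\begin{equation}
\mu(\sigma)\bydef\frac{e^{-\beta H(\sigma)}}{Z^{\Potts}},\qquad Z^{\Potts}\bydef\sum_{\sigma\in[q]^V}e^{-\beta H(\sigma)}.
\end{equation}

We study two algorithmic problems, each with an accuracy parameter $\eps\in(0,1)$. An \emph{FPRAS} returns, with probability at least $3/4$, a number within a factor $e^{\pm\eps}$ of $Z^{\Potts}$. An \emph{efficient sampling scheme} returns a coloring whose law is within $\eps$ of $\mu$ in total variation. Both must run in time polynomial in $N$ and $1/\eps$. As $\beta$ is real, we charge unit cost for elementary real operations and for tosses of biased coins.

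Borgs, Chayes, Helmuth, Perkins and Tetali \cite[Theorem~1.1]{BCHPT} proved that both algorithms exist for each $\beta\ge0$ when $d\ge2$ and $q\ge q_0(d)$. Their $q_0(d)$ grows faster than exponentially, and they asked whether this condition can be removed. Our main result removes it in all high dimensions.

\begin{theorem}\label{thm:main}
There is an absolute constant $d_0$ such that the following holds for all integers $d\ge d_0$ and $q\ge3$. The $q$-state Potts model on $\tor$ has an FPRAS and an efficient sampling scheme at every $\beta\ge0$. The algorithms take $\beta$ as an input and run in time $(N/\eps)^{C}$, where $C$ depends only on $d$ and $q$.
\end{theorem}

The case $q=2$ is known on all graphs \cite{JS,RW}. Since $d_0$ does not depend on $q$, applying \cite{BCHPT} in each of the dimensions below $d_0$ gives the following.

\begin{cor}\label{cor:finite}
For all but finitely many pairs of integers $d,q\ge2$, the $q$-state Potts model on $\tor$ has an FPRAS and an efficient sampling scheme at each $\beta\ge0$. In particular, $q_0(d)$ can be replaced by an absolute constant, and by $2$ when $d\ge d_0$.
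\end{cor}

We first place these results in context, then state a companion theorem for the random cluster model, and then outline the proof.

\subsection{Context and motivation: algorithms across a phase transition}

For $q\ge3$, approximating the Potts partition function is \#BIS-hard on general graphs \cite{GJ}. Algorithms that work at all temperatures are therefore expected to need special properties of the graph.

On tori, let $\beta_c=\beta_c(d,q)$ be the critical point of $\Z^d$. The range $\beta<\beta_c$ is understood for all $q$. Gheissari and Sinclair \cite{GS}, building on \cite{DRT,HS}, showed that the random cluster dynamics mixes in $O(N\log N)$ steps there, and fast mixing of the Potts Glauber dynamics was recently proved in \cite{BGPZ,YK}. Sufficiently large $\beta$ is also covered for all $q$ \cite{HPR,GS}. For $d,q\ge3$ this leaves an interval that starts at $\beta_c$ and includes it. To our knowledge, all previous polynomial-time algorithms for that whole interval require $q$ to be large in terms of $d$. The algorithms of \cite{BCHPT} must moreover be told whether $\beta=\beta_c$, and their time bounds degenerate as $\beta$ approaches $\beta_c$.

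On random regular graphs, Galanis and \v Stefankovi\v c \cite{GaSt} recently obtained samplers at all temperatures for all $q>2$. They show that the disagreements between two independent samples from a phase form small tree-like components. From this they derive a weak Poincar\'e inequality, which they combine with annealing, as in \cite{HMRW}, and with monotonicity. Our algorithms follow this scheme. Their control of disagreements uses planted random graph models, which are not available on a lattice. Our main contribution is to obtain such control on the torus.

\subsection{The Potts model in high dimensions}

For large $d$ the natural parameter is $J\bydef2d\beta$. For $q\ge3$, mean-field theory has a first-order transition at
\begin{equation}\label{eq:Jc}
J_c=\frac{2(q-1)}{q-2}\log(q-1),
\end{equation}
where one disordered and $q$ ordered states coexist \cite{EW}. Biskup and Chayes \cite{BC} used infrared bounds to show that the transition on $\Z^d$ is also of first order when $d$ is large in terms of $q$. We take from them the idea of using Gaussian domination \cite{FSS} to enforce the mean-field equation.

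For fixed $q$ and large $d$, neither phase is a small perturbation of a ground state. For example, when $q=3$ the ordered mean-field state at $J_c$ gives minority colors to a third of the vertices. The contour expansion of \cite{BCHPT} does not apply in this regime.

\subsection{Random cluster model}

Put $\lambda=e^\beta-1$ and $\Omega=2^E$. For $\omega\in\Omega$ let $\comp(\omega)$ be the number of components of $(V,\omega)$. The \emph{random cluster measure} $\phi=\phi_\lambda$ is given by
\[
w_\lambda(\omega)\bydef\lambda^{|\omega|}q^{\comp(\omega)},\qquad Z(\lambda)\bydef\sum_{\omega\in\Omega}w_\lambda(\omega),\qquad \phi_\lambda\bydef w_\lambda/Z(\lambda).
\]
We use the following standard facts \cite{Grimmett}. Let $\sigma\sim\mu$, and let $U=(U_e)_{e\in E}$ be independent uniform variables in $[0,1]$. Then
\begin{equation}\label{eq:ES}
\omega(\sigma,U)\bydef\{xy\in E:\sigma_x=\sigma_y,\ U_{xy}\le1-e^{-\beta}\}
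\end{equation}
has law $\phi$, and given this edge set, $\sigma$ assigns independent uniform colors to its components. Also $Z^{\Potts}=e^{-\beta|E|}Z(\lambda)$. So it suffices to count and sample for $\phi$.

The \emph{Glauber dynamics} $\cP=\cP_\lambda$ picks a uniform edge and resamples it from $\phi$ given the other edges. The edge is included with probability $\lambda/(1+\lambda)$ if the other edges connect its endpoints, and $\lambda/(q+\lambda)$ otherwise. This probability increases with both $\lambda$ and the configuration. In particular $\phi_\lambda$ is stochastically increasing in $\lambda$.

Let $\Lambda(\omega)$ be the fraction of vertices in a largest component of $\omega$, and set
\[
\Omega_\dis\bydef\{\Lambda\le\tfrac1{10}\},\qquad\Omega_\ord\bydef\{\Lambda>\tfrac1{10}\},\qquad\Omega_\midd\bydef\{\tfrac1{20}\le\Lambda\le\tfrac15\}.
\]
Write $\omega_\dis=\emptyset$ and $\omega_\ord=E$.

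\begin{theorem}\label{thm:dyn}
For integers $d\ge d_0$ and $q\ge3$ there are $c,C>0$ with the following property. Let $\lambda>0$, $\eps\in(0,1)$ and $\ell\in\{\dis,\ord\}$, and suppose $\phi_\lambda(\Omega_\ell)\ge\eps$. Then
\[
\|\cP_\lambda^s(\omega_\ell,\cdot)-\phi_\lambda(\cdot\mid\Omega_\ell)\|_{TV}\le\eps\qquad\text{whenever }(N/\eps)^C\le s\le e^{cn^{d-1}}.
\]
\end{theorem}

For comparison, \cite{GS} bounds the time to equilibrate from these initial states at $\beta_c$ by $N^{O((\log N)^{d-2})}$, for $d\ge3$ and real $q$ large in terms of $d$.

\subsection{Proof overview}

We transform one sample from a phase into an independent one through a sequence of configurations, each with law $\phi$. Except with probability $N^{O(1)}e^{-ck}$, each step changes only a region with at most $k$ boundary edges. Comparing such a change with the Glauber dynamics costs a factor $e^{O(k)}$, whatever the volume of the region. Taking $k$ of order $\log(N/\eps)$ gives polynomial bounds.

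\begin{enumerate}
\item Section~\ref{sec:local} proves the comparison and applies it at high temperature.
\item Section~\ref{sec:rep} gives two transformations. In the ordered phase we exchange the colors of the two samples on the clusters of a bond process. For small $q$ the mean-field branching number of this process exceeds one in the disordered phase, so there we exchange $\Z/q\Z$-valued flows instead. Flows live on cycles, which are rare in high dimensions.
\item Section~\ref{sec:est} shows that the exchanged regions are small. Away from a sparse set of defects, a local average of the colors nearly solves the mean-field equation. It therefore cannot move away from a stable solution without meeting many defects. Near a stable solution, the relevant exchange process is subcritical. A Peierls argument combines these two facts.
\item Sections~\ref{sec:count} and~\ref{sec:sample} give the algorithms. We anneal toward $\lambda$ from both sides. The estimate for each phase never exceeds the truth in expectation, so a phase of negligible weight does no harm. This is why $\beta_c$ is not needed.
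\end{enumerate}

Throughout, $q\ge3$. The letters $c,C$ denote positive constants that depend only on $d,q$ and may change between lines, while $c_0,c_1,c_2$ are absolute. ``For large $d$'' means for $d$ above an absolute constant. We write $B(x,r)$ for the ball of radius $r$ in the graph distance.

\section{Local changes and Poincar\'e inequalities}\label{sec:local}

For $f\colon\Omega\to\R$, the Dirichlet form of the Glauber dynamics is
\[
\cE(f)\bydef\ip f{(I-\cP)f}_\phi=\frac1{2|E|}\sum_{e\in E}\E\big(f(\omega)-f(\omega^e)\big)^2,
\]
where $\omega\sim\phi$ and $\omega^e$ is obtained by resampling $e$.

For $W\subseteq V$, let $E(W)$ be the set of edges with at least one endpoint in $W$, and $\partial W$ the set with exactly one. Call $W$ \emph{$k$-small} if $|W|\le N/2$ and $|\partial W|\le k$. The edge-isoperimetric inequality of Bollob\'as and Leader \cite{BL} gives $|\partial W|\ge|W|^{1-1/d}$ for $|W|\le N/2$. Such sets therefore satisfy
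\begin{equation}\label{eq:iso}
|W|\le\iota(|\partial W|),\qquad\text{where }\iota(t)\bydef t\min\{t,n\}.
\end{equation}
The next lemma is a form of the cut-width bound for Glauber dynamics; compare \cite{BKMP,BCT}.

\begin{lemma}\label{lem:local}
Let $W$ be $k$-small, and let $\omega_0,\omega_1$ each have law $\phi$, with any coupling. Then
\[
\E\big[(f(\omega_0)-f(\omega_1))^2;\ \omega_0\triangle\omega_1\subseteq E(W)\big]\le4|E|^2q^{35k}\cE(f).
\]
\end{lemma}

\begin{proof}
Let $\bar f$ be the conditional expectation of $f$ given the edges outside $E(W)$. On the event in question $\bar f(\omega_0)=\bar f(\omega_1)$, so the left side is at most $4\E_\phi(f-\bar f)^2$. Fix the configuration outside $E(W)$, and let $\pi$ be the conditional law on $E(W)$.

For $0\le i<n$, let $W_i$ consist of the vertices of $W$ with first coordinate $i$. A line in the first coordinate direction that meets $W$ either contains an edge of $\partial W$ or lies inside $W$. Hence $|W_i|\le k+|W|/n\le2k$ by \eqref{eq:iso}.

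Give level $i$ to the edges within the $i$th hyperplane and to those joining it to the next one. Order $E(W)$ by level, breaking ties arbitrarily. Fix $e\in E(W)$ of level $i$, and let $E_<$ and $E_>$ be the edges before and after it. Let $Y$ consist of $W_0\cup W_i\cup W_{i+1}$, where $W_n=W_0$, and the outer endpoints of $\partial W$. Then $|Y|\le7k$. For a vertex outside $Y$, all incident edges lie in just one of $E_<$, $E_>$ and $E\setminus E(W)$. So the number of components avoiding $Y$ is a function of the configuration on $E_<$ plus a function of the configuration on $E_>$. At most $7k$ components meet $Y$. Thus
\[
q^{-7k}\le\pi/\tilde\pi\le q^{7k}
\]
for a probability measure $\tilde\pi$ under which $E_<$, $e$ and $E_>$ are independent.

Take independent $\zeta,\zeta'\sim\pi$ and change $\zeta$ into $\zeta'$ one edge at a time, in order. The configurations just before and after the change at $e$ are described by $(\zeta'_{E_<},\zeta_e,\zeta'_e,\zeta_{E_>})$. The law of this tuple is at most $q^{14k}$ times the product of the corresponding marginals of $\tilde\pi$. The law of a $\pi$-sample together with a resampled value at $e$ is at least $q^{-21k}$ times the same product. By Cauchy--Schwarz,
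\[
\Var_\pi f=\tfrac12\E(f(\zeta)-f(\zeta'))^2\le\tfrac12|E|\,q^{35k}\sum_{e\in E(W)}\E(f(\zeta)-f(\zeta^e))^2 .
\]
Averaging over the outside configuration gives $\E_\phi(f-\bar f)^2\le|E|^2q^{35k}\cE(f)$.
\end{proof}

\subsection{High temperatures}

From now on we identify color $i$ with the basis vector $\be_i\in\R^q$. Let $\Sx\subset\R^q$ be the simplex of probability vectors. Let $P$ be the operator that averages a function on $V$ over the $2d$ neighbors of a vertex, and put $m\bydef P\sigma$. Given all other colors, $\sigma_x$ has law $F(m_x)$, where
\[
F(h)_i\bydef\frac{e^{Jh_i}}{\sum_je^{Jh_j}} .
\]

\begin{lemma}\label{lem:HT}
If $J\le\frac12\log q$, then $\Var_\phi f\le N^C\cE(f)$ for all $f$.
\end{lemma}

\begin{proof}
On $\Sx$ we have $F(h)_i\le e^J/q\le q^{-1/2}$. Recoloring a neighbor of $x$ from $i$ to $j$ adds $\beta(\be_j-\be_i)$ to $Jm_x$. Along this segment $F$ moves in total variation at speed at most $\beta(F_i+F_j)\le2\beta q^{-1/2}$. The Dobrushin influences therefore sum to at most $2Jq^{-1/2}\le q^{-1/2}\log q<3/4$. By path coupling, the single-site dynamics for $\mu$ has spectral gap at least $1/(4N)$ \cite[Chapters~13--14]{LP}.

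View $f$ as a function of the independent variables $\sigma$ and $(U_e)$ through \eqref{eq:ES}. By tensorization of variance, $\Var_\phi f$ is at most twice the sum of the mean square changes of $f$ on resampling one $\sigma_x$ or one $U_e$. Each resampling preserves the law $\phi$ and changes only edges at one vertex. Apply Lemma~\ref{lem:local} with $W$ a singleton.
\end{proof}

\section{Two-copy representations}\label{sec:rep}

Let $(\sigma,U)$ and $(\sigma',U')$ be independent copies, and put $\omega=\omega(\sigma,U)$ and $\omega'=\omega(\sigma',U')$. A prime on a quantity defined from $\sigma$ will denote the same quantity for $\sigma'$.

\subsection{Exchanging colors and flows}

Let $D_x\bydef\sigma_x-\sigma'_x\in\R^q$. We define two random graphs on $V$.
\begin{itemize}
\item The graph $G_\ord$ contains the edge $xy$ with probability $1-\exp(-\beta(D_x\cdot D_y)_+)$. Given $(\sigma,\sigma')$, these choices are independent of each other and of $U,U'$.
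\item The graph $G_\dis$ consists of the edges that lie on a cycle of $\omega$ or on a cycle of $\omega'$.
\end{itemize}
The first is a Potts version of the two-replica representation of Chayes, Machta and Redner \cite{CMR}, and is related to disagreement percolation \cite{vdB}. The second is adapted to the coupling of random clusters with flows \cite{GrJa,ZMED}.

\begin{lemma}\label{lem:exchange}
Let $\ell\in\{\dis,\ord\}$ and let $\cW$ be a family of $k$-small sets. Let $\mathcal C$ be the event that every component of $G_\ell$ lies in a member of $\cW$. Then
\[
\E\big[(f(\omega)-f(\omega'))^2;\ \mathcal C\big]\le16\,|\cW|\,|E|^4q^{35k}\cE(f).
\]
\end{lemma}

\begin{proof}
We construct $\omega=\omega_0,\omega_1,\dots,\omega_s=\omega'$, with $s\le2|E|$ deterministic, such that each $\omega_j$ has law $\phi$ and, on $\mathcal C$, each $\omega_{j-1}\triangle\omega_j$ lies in $E(W)$ for some $W\in\cW$. The lemma then follows from Cauchy--Schwarz, a sum over $W$, and Lemma~\ref{lem:local}.

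Suppose $\ell=\ord$, and put $\Sigma_x=\sigma_x+\sigma'_x$. Since $\sigma_x\cdot\sigma_y+\sigma'_x\cdot\sigma'_y=\frac12(\Sigma_x\cdot\Sigma_y+D_x\cdot D_y)$, the probability of $(\sigma,\sigma',G_\ord)$ is proportional to
\[
\prod_{xy\in E}e^{\frac\beta2(\Sigma_x\cdot\Sigma_y-|D_x\cdot D_y|)}\prod_{xy\in G_\ord}\big(e^{\beta(D_x\cdot D_y)_+}-1\big).
\]
Exchanging $\sigma$ and $\sigma'$ on a component of $G_\ord$ reverses the sign of $D$ there and preserves this weight. Order $V$, and for $0\le j\le N$ perform the exchange on all components that meet the first $j$ vertices. This is a measure-preserving involution, so the resulting first coloring $\sigma^j$ has law $\mu$. Take $\omega_j=\omega(\sigma^j,U)$. Since $\sigma^N=\sigma'$, we can finish by replacing $U_e$ with $U'_e$ one edge at a time.

Suppose $\ell=\dis$. Orient the edges, and call $\eta\colon E\to\Z/q\Z$ a \emph{flow} if its divergence vanishes at every vertex. There are $q^{|\omega|-N+\comp(\omega)}$ flows supported in $\omega$. Let $\eta$ be a uniform one, and choose $\eta'$ independently in the same way for $\omega'$. The probability of $(\omega,\eta,\omega',\eta')$ is then proportional to $(\lambda/q)^{|\omega|+|\omega'|}$.

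Partition $E$ into the edge sets of the components of $\operatorname{supp}\eta\cup\operatorname{supp}\eta'$ and the remaining single edges. Exchanging $(\omega,\eta)$ and $(\omega',\eta')$ on one part preserves the flow conditions, the support conditions, the weight and the partition. Order $E$, and obtain $\omega_j$ by performing the exchange on all parts that meet the first $j$ edges. As before, $\omega_j\sim\phi$. A flow vanishes on bridges, so every part is a single edge or lies in a component of $G_\dis$.
\end{proof}

\subsection{Cells}

Call two edges \emph{linked} if they lie in a common unit square. A \emph{cell} is a nonempty set $W\subseteq V$ with $|W|\le N/2$ such that $\partial W$ is connected under linking. Let $\cW_k$ consist of the cells with $|\partial W|\le k$ and the balls $B(x,d^3)$. These sets are all $k$-small when $n$ is large and $k\ge k_0(d)$.

In a graph of maximum degree $\Delta$, a given vertex lies in at most $(e\Delta)^s$ connected sets of size $s$ \cite{BCKL}. Since $\partial W$ determines $W$ up to complementation,
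\begin{equation}\label{eq:cells}
|\cW_k|\le Ne^{Ck}.
\end{equation}
The following parity argument is standard; compare \cite{BCT,Timar}.

\begin{lemma}\label{lem:cells}
Let $A\subseteq V$, and suppose each linked component of $\partial A$ has fewer than $n^{d-1}$ edges. Then these components are the boundaries of cells $W_1,\dots,W_s$, and $\bigcup_iW_i$ contains $A$ or $V\setminus A$. If it contains $A$, and $A$ is nonempty and connected, then one $W_i$ contains $A$.
\end{lemma}

\begin{proof}
A linked component meets each unit square in an even number of edges. It also misses one of the $n^{d-1}$ straight loops in each coordinate direction. These squares and loops generate the cycle space modulo $2$. Hence the component is a cut, and its smaller side is a cell. The function $\one_A+\sum_i\one_{W_i}$ is then constant modulo $2$, which gives the covering claim. Finally $\partial W_i\subseteq\partial A$, so a connected $A$ that meets $W_i$ lies inside it.
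\end{proof}

\section{Estimates within a phase}\label{sec:est}

This section proves the estimate on which the algorithms rest.

\begin{prop}\label{prop:key}
For large $d$ and all $q\ge3$ there are $c,C,n_0$ such that the following hold for all $n\ge n_0$ and $\lambda>0$.
\begin{enumerate}[(a)]
\item $\phi(\Omega_\midd)\le e^{-cn^{d-1}}$.
\item For $\ell\in\{\dis,\ord\}$, $f\colon\Omega\to[0,1]$ and $0\le k<n^{d-1}$,
\[
\E\big[(f(\omega)-f(\omega'))^2;\ \omega,\omega'\in\Omega_\ell\big]\le N^C\big(e^{Ck}\cE(f)+e^{-ck}\big).
\]
\end{enumerate}
\end{prop}

Until the last paragraph of the section we assume $J\ge\frac12\log q$, so that $J>1/2$ and $q\le e^{2J}$. We also assume that $d$ is large, and that $n$ is large in terms of $d$.

\subsection{Mean-field input}

On $\R^q$, write $\|\cdot\|$ for the supremum norm and $|\cdot|$ for the Euclidean norm. Define
\[
\Psi(h)\bydef\log\sum_ie^{Jh_i}-\frac J2|h|^2,\qquad\Psi^*\bydef\max_{\Sx}\Psi .
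\]
Let $\tau_0\in\Sx$ be uniform. For $i\in[q]$, the vector $\tau_i\in\Sx$ will have $i$th coordinate $a\ge2/3$ and all other coordinates equal. Thus $\|\tau_i-\tau_j\|\ge1/3$ for $0\le i<j\le q$.

To each of these vectors we attach \emph{kernels} $\psi(s,t)\in[0,3]$, where $s=(s_1,s_2)$ and $t=(t_1,t_2)$ are pairs of colors. The kernels of $\tau_0$ are $\one\{s_1=t_1\}$ and $\one\{s_2=t_2\}$. For $i\ge1$, the only kernel of $\tau_i$ is
\begin{equation}\label{eq:kernel}
\psi(s,t)=\big((s_1-s_2)\cdot(t_1-t_2)\big)_+\frac{v_i(t)}{v_i(s)},\qquad v_i(s)\bydef\begin{cases}1&\text{if color $i$ occurs in $s$},\\3/4&\text{otherwise.}\end{cases}
\end{equation}

\begin{lemma}\label{lem:MF}
There are absolute constants $\delta_0,J_0>0$ with the following property. For each $q\ge3$ and $J\ge\frac12\log q$ one can choose $a\in[2/3,1]$, $r\in[\delta_0,10^{-3}]$, $\rho\in[1/10,1-\delta_0]$, and a set $\cM$ equal to $\{\tau_0\}$, $\{\tau_1,\dots,\tau_q\}$ or their union, so that (i)--(iv) hold. Here $h\in\Sx$ is called \emph{near} $\tau$ if $\|h-\tau\|\le r+\delta_0$.
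\begin{enumerate}[(i)]
\item If $h$ is near $\tau\in\cM$, then $\|F(h)-\tau\|\le r-\delta_0$.
\item If $h\in\Sx$ and $\|h-\tau\|\ge r/2$ for all $\tau\in\cM$, then $\Psi(h)\le\Psi^*-\delta_0J$.
\item If $h,h'$ are near $\tau\in\cM$ and $t\sim F(h)\otimes F(h')$, then $J\,\E\psi(s,t)\le\rho e^{-\delta_0J}$ for each $s$ and each kernel $\psi$ of $\tau$.
\item If $J>J_0$ then $\rho=1/10$. If $J=\frac12\log q$ then $\cM=\{\tau_0\}$.
\end{enumerate}
\end{lemma}

The proof is in Appendix~\ref{app:MF}. We fix these objects and set
\[
\delta=\delta_0/100,\qquad\theta=d^{-2/3},\qquad R=\lceil\sqrt d\,\rceil,\qquad L=d^2,\qquad T=d^8 .
\]
A set of vertices is \emph{scattered} if its pairwise distances exceed $d^9$.

\subsection{Defects}

Let $Q=(I+P)/2$, and define the smoothed field $M\bydef Q^Tm$, which takes values in $\Sx$. It varies slowly:
\begin{equation}\label{eq:lip}
\|M_x-M_y\|\le\delta\qquad\text{if }\dist(x,y)\le d^3.
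\end{equation}
To see this, note that a $Q$-step picks a coordinate and adds to it a centered $\mathrm{Bin}(2,\frac12)$ variable. If a given coordinate is picked $j$ times, the law of its displacement is within $\binom{2j}j4^{-j}\le(j+1)^{-1/2}$ of its unit shift in total variation. For $j\sim\mathrm{Bin}(T,1/d)$ we have $\E(j+1)^{-1}\le d/T$. So $M$ changes by at most $d^{-7/2}$ along an edge.

Write $s_x=(\sigma_x,\sigma'_x)$. The \emph{$\tau$-loads} at $x$ are the numbers $\beta\sum_{y\sim x}\psi(s_x,s_y)$, where $\psi$ is a kernel of $\tau$.

\begin{defn}
A vertex $x$ is a \emph{defect} if at least one of the following holds.
\begin{enumerate}[(D1)]
\item In one of the two copies, $\|m_y-M_y\|>\delta$ for some $y\in B(x,1)$.
\item In one of the two copies, $\|m_x-\frac1{2d}\sum_{y\sim x}F(m_y)\|>\delta$.
\item For some $\tau\in\cM$, both $m_y$ and $m'_y$ are near $\tau$ for all $y\sim x$, and a $\tau$-load at $x$ exceeds $\rho$.
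\end{enumerate}
\end{defn}

For $g,h\colon V\to\R^q$ put $\ip gh=\sum_xg_x\cdot h_x$. Gaussian domination \cite{FSS} states that
\begin{equation}\label{eq:GD}
\E\exp\ip\sigma{(I-P)g}\le\exp\Big(\frac{\ip g{(I-P)g}}{2J}\Big).
\end{equation}
It is often stated only for even $n$, so Appendix~\ref{app:GD} gives the proof for all $n$.

\begin{lemma}\label{lem:defects}
Let $X$ be scattered, and let $S=\bigcup_{x\in X}S_x$, where $S_x\subseteq B(x,d^3)$ and $|S_x|\le d^2$. If the points of $S$ have pairwise distances at least $5$, then
\[
\P(\text{all points of $S$ are defects})\le e^{-c_0d|S|}.
\]
\end{lemma}

\begin{proof}
Distinguish three kinds of defect: (D1) for $\sigma$; (D1) for $\sigma'$; and (D2) or (D3). At least a third of the points share a kind. At the cost of a factor $3\cdot2^{|S|}$ and a smaller $c_0$, we may assume that all of them do.

\emph{Condition (D1).} For each $z\in S$ choose a vertex $y(z)\in B(z,1)$, a color and a sign that witness the condition. There are $(2q(2d+1))^{|S|}$ choices. Let $u\colon V\to\R^q$ equal the chosen signed basis vector at each $y(z)$ and vanish elsewhere. We must bound $\P(\ip u{m-M}>\delta|S|)$.

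Put $\tilde u=Pu$ and $g=\frac12\sum_{t<T}Q^t\tilde u$. Then $(I-P)g=(I-Q^T)\tilde u$, and so $\ip u{m-M}=\ip\sigma{(I-P)g}$. The vertices $y(z)$ have disjoint neighborhoods, so $\ip{\tilde u}{\tilde u}=|S|/(2d)$. We claim that
\begin{equation}\label{eq:energy}
\ip g{(I-P)g}\le3\ip{\tilde u}{\tilde u}.
\end{equation}
The contributions to $g$ from different $x\in X$ have supports at distance at least $2$, so it is enough to treat $|X|=1$. As $n$ is large, we may then compute on $\Z^d$. Let $\hat P(\vartheta)=d^{-1}\sum_i\cos\vartheta_i$, and integrate against the uniform probability measure on $[-\pi,\pi]^d$. The support of $\tilde u$ has at most $2d^3$ points, so
\[
\ip g{(I-P)g}\le\int\frac{|\hat{\tilde u}|^2}{1-\hat P}\le\ip{\tilde u}{\tilde u}\Big(2+2d^3\int_{\hat P>1/2}\frac1{1-\hat P}\Big).
\]
By Hoeffding's inequality, $\{\hat P>1/2\}$ has measure at most $e^{-d/8}$. By Jensen's inequality, $\int(1-\hat P)^{-2}$ is at most its value in dimension $5$, which is finite. Cauchy--Schwarz now gives \eqref{eq:energy}.

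Applying \eqref{eq:GD} to multiples of $g$ yields $\P(\ip u{m-M}>\delta|S|)\le\exp(-\delta^2dJ|S|/3)$. Since $q\le e^{2J}$ and $J>1/2$, this absorbs the number of choices for large $d$.

\emph{Conditions (D2) and (D3).} The neighbors of points of $S$ form an independent set. Condition on both colorings at all other vertices. This fixes $s_z$ for $z\in S$, and $m_y,m'_y$ for $y\sim z$. The pairs $s_y$ become independent, with laws $F(m_y)\otimes F(m'_y)$. The events at different $z$ are therefore independent, and it suffices to bound one of them.

The vector in (D2) is an average of $2d$ independent centered vectors, and its expected Euclidean norm is at most $(2d)^{-1/2}\le\delta/2$. By the bounded differences inequality, (D2) has probability at most $2e^{-\delta^2d/2}$.

In (D3), the conditioning leaves at most one possible $\tau$. Each of its loads is a sum of independent terms in $[0,3\beta]$, with mean at most $\rho e^{-\delta_0J}$ by Lemma~\ref{lem:MF}(iii). By the Chernoff bound, the load exceeds $\rho$ with probability at most
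\[
\exp\Big(-\frac{\rho}{3\beta}\big(\delta_0J-1+e^{-\delta_0J}\big)\Big).
\]
For $J>1/2$, the inner bracket is at least a positive absolute multiple of $J$. Since $J/\beta=2d$ and $\rho\ge1/10$, the lemma follows.
\end{proof}

\subsection{Routes}

We now count paths while skipping over the surroundings of defects. Call a vertex \emph{clean} if there is no defect within distance $R$ of it.

\begin{defn}
A \emph{route} from $x$ is a sequence $x=y_0,y_1,\dots,y_L$ together with a set $\mathcal I\subseteq\{0,\dots,L-1\}$ of \emph{jumps}, such that
\begin{itemize}
\item $y_j\sim y_{j+1}$ for $j\notin\mathcal I$, and $\dist(y_j,y_{j+1})\le3R+1$ for $j\in\mathcal I$;
\item the vertices $y_j$, $j\in\mathcal I$, have pairwise distances greater than $3R$.
\end{itemize}
It is \emph{admissible} if $\mathcal I$ is exactly the set of $j<L$ for which $y_j$ is not clean. The vertex $x$ is \emph{crowded} if some admissible route from $x$ has at least $\theta L$ jumps.
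\end{defn}

All vertices within distance $R+1$ of a route from $x$ lie in $B(x,d^3)$. Any walk from $x$ that ends outside $B(x,d^3)$ has a \emph{reduction}, which is an admissible route. To form it, repeat the following $L$ times. At a clean vertex, take the next step of the walk. At any other vertex $y$, jump to the position that follows the last visit of the walk to $B(y,3R)$.

For $\tau\in\cM$ put $V_\tau\bydef\{x:\|M_x-\tau\|\le r\}$. These sets are disjoint.

\begin{lemma}\label{lem:crowded}
\leavevmode
\begin{enumerate}[(a)]
\item If $X$ is scattered, then $\P(\text{all points of $X$ are crowded})\le e^{-L|X|}$.
\item If $x$ is not crowded, then at most $\delta L$ of the vertices $x+(j,0,\dots,0)$, $0\le j<L$, are defects.
\item If $x\in V_\tau$ is not crowded, then all its neighbors lie in $V_\tau$. The same holds for $V'_\tau$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) For each $x\in X$, take an admissible route with $i\ge\theta L$ jumps, and a defect within distance $R$ of the start of each jump. These defects are more than $R\ge5$ apart. The route and the defects can be chosen in at most $(4d)^L(2d+1)^{(4R+1)i}$ ways. By Lemma~\ref{lem:defects}, the probability is at most the $|X|$th power of
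\[
\sum_{i\ge\theta L}(4d)^L(2d+1)^{(4R+1)i}e^{-c_0di}.
\]
This is at most $e^{-L}$ for large $d$, because $R\log d=o(d)$ and $\log d=o(\theta d)$.

(b) Reduce a long straight walk from $x$. Among its first $L$ vertices, every defect is the start of a jump or is skipped by one. There are at most $(3R+1)\theta L\le\delta L$ such vertices.

(c) By (b) there is a vertex $z\in B(x,L)$ that is not a defect. For $y\sim z$, \eqref{eq:lip} and the failure of (D1) give $\|m_y-\tau\|\le r+2\delta$. So $\|F(m_y)-\tau\|\le r-\delta_0$ by Lemma~\ref{lem:MF}(i). The failure of (D2) and (D1) then gives $\|M_z-\tau\|\le r-\delta_0+2\delta$. By \eqref{eq:lip}, each neighbor of $x$ is in $V_\tau$.
\end{proof}

Write $G_\tau=G_\dis$ if $\tau=\tau_0$, and $G_\tau=G_\ord$ otherwise. We next define when a route is \emph{$\tau$-open}. For $\tau\ne\tau_0$, this means that the edges $y_jy_{j+1}$, $j\notin\mathcal I$, are distinct and belong to $G_\ord$.

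For $\tau=\tau_0$, consider a labeling of the steps $j\notin\mathcal I$ by the two copies $\omega,\omega'$. A \emph{run} is a maximal interval of non-jump steps with the same label. It is \emph{inner} if it is immediately preceded and followed by non-jump steps. We say that a copy has a \emph{detour} from $y$ to $z$ if $y\ne z$ and the copy contains a self-avoiding path from $y$ that either has length $R$, or is shorter and ends at $z$. The route is $\tau_0$-open if, for some labeling, the following events occur disjointly in the pair $(\omega,\omega')$:
\begin{itemize}
\item for each $j\notin\mathcal I$, the edge $y_jy_{j+1}$ belongs to the copy given by its label;
\item for each inner run, the copy given by its label has a detour from the first vertex of the run to the last.
\end{itemize}

A vertex $x$ is \emph{leaky} if it is not crowded and, for some $\tau$, it lies in $V_\tau\cap V'_\tau$ and there is an admissible $\tau$-open route from $x$.

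\begin{lemma}\label{lem:leaky}
\leavevmode
\begin{enumerate}[(a)]
\item If $x\in V_\tau\cap V'_\tau$ is neither crowded nor leaky, then its component in $G_\tau$ lies in $B(x,d^3)$.
\item If $X$ is scattered, then $\P(\text{all points of $X$ are leaky}\mid\sigma,\sigma')\le e^{-c_1L|X|}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Suppose $G_\tau$ joins $x$ to a vertex $z\notin B(x,d^3)$. We find an admissible $\tau$-open route. If $\tau\ne\tau_0$, reduce a self-avoiding path from $x$ to $z$.

If $\tau=\tau_0$, consider the nontrivial $2$-edge-connected components of $\omega$ and those of $\omega'$. Take a shortest chain $K_1,\dots,K_s$ of these in which $x\in K_1$, $z\in K_s$, and $K_i,K_{i+1}$ share a vertex $x_i$. Put $x_0=x$ and $x_s=z$. By minimality the $K_i$ are distinct and $x_{i-1}\ne x_i$. Distinct components in one copy are vertex-disjoint, so the chain alternates between the copies.

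By Menger's theorem, $K_i$ contains two edge-disjoint paths from $x_{i-1}$ to $x_i$. Call one primary and the other spare. Concatenate the primary paths, label their edges by their copies, and reduce the resulting walk. Each inner run is an entire primary path, and an initial segment of the corresponding spare path is a detour for it. No edge of either copy is used twice, so the route is $\tau_0$-open.

(b) Condition on $(\sigma,\sigma')$. The edges of $\omega$, $\omega'$ and $G_\ord$ are now independent, and whether $x$ is leaky depends only on edges in $B(x,d^3)$. It therefore suffices to treat a single $x\in V_\tau\cap V'_\tau$ that is not crowded. By \eqref{eq:lip}, (D1) and (D3),
\begin{equation}\label{eq:load}
\text{all $\tau$-loads are at most $\rho$ at each non-defect in $B(x,d^3-1)$.}
\end{equation}
Put $\kappa=(1-\rho)/2$. We claim that, for fixed $\mathcal I$, the probability that there is an admissible $\tau$-open route with jump set $\mathcal I$ is at most
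\begin{equation}\label{eq:routes}
(2/\kappa)^{|\mathcal I|+1}\,(2d+1)^{(3R+1)|\mathcal I|}\,\big(\rho(1+\kappa)\big)^{L-|\mathcal I|}.
\end{equation}

Suppose $\tau=\tau_i$ with $i\ge1$. By \eqref{eq:kernel}, an edge $yz$ belongs to $G_\ord$ with probability at most $\beta\psi(s_y,s_z)v_i(s_y)/v_i(s_z)$. The ratios telescope between jumps, and contribute at most $(4/3)^{|\mathcal I|+1}$. Now sum over $y_L,y_{L-1},\dots,y_1$ in turn. A jump contributes at most $(2d+1)^{3R+1}$, and any other step contributes at most $\rho$ by \eqref{eq:load}. This gives \eqref{eq:routes}.

Suppose $\tau=\tau_0$. At a vertex covered by \eqref{eq:load}, the expected degree in either copy is at most $\rho$, and any one incident edge is present with probability at most $\min\{\beta,\rho\}$. Summing over paths, a detour from a clean vertex of the route to a prescribed vertex has probability at most
\[
\frac{\min\{\beta,\rho\}}{1-\rho}+\rho^R\le\kappa .
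\]
The inequality holds for large $d$ because either $\beta\le J_0/(2d)$ or $\rho=1/10$.

The BK inequality \cite{BK} bounds the probability that increasing events occur disjointly under a product measure by the product of their probabilities. For a fixed labeling, summing over the vertices as before therefore gives at most
\[
(2d+1)^{(3R+1)|\mathcal I|}\rho^{L-|\mathcal I|}\kappa^{\#\{\text{inner runs}\}}.
\]
The non-jump steps form at most $|\mathcal I|+1$ intervals. An interval with $j$ label changes has at least $j-1$ inner runs. So, on an interval of length $l$, the sum over labelings of the last factor is at most $(2/\kappa)(1+\kappa)^l$. This gives \eqref{eq:routes} again.

Finally, $\kappa\ge\delta_0/2$ and $\rho(1+\kappa)\le1-\delta_0/2$. Since $x$ is not crowded, only sets with $|\mathcal I|<\theta L$ occur. As $d\to\infty$ there are $e^{o(L)}$ such sets, and the first two factors of \eqref{eq:routes} are $e^{o(L)}$ because $\theta R\log d\to0$.
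\end{proof}

\subsection{A Peierls estimate}

Let $\Gamma$ be the set of vertices that are crowded or leaky. Summing over which points are crowded, Lemmas~\ref{lem:crowded}(a) and~\ref{lem:leaky}(b) give
\begin{equation}\label{eq:product}
\P(X\subseteq\Gamma)\le\alpha^{|X|}\quad\text{for scattered }X,\qquad\alpha\bydef e^{-c_2d^2}.
\end{equation}
Join two points of $\Gamma$ if they are within distance $d^9$, and let $\Gamma_1,\Gamma_2,\dots$ be the resulting components. Let $\cA_k$ be the event that
\[
2d|\Gamma_i|\le k\ \text{ for all }i,\qquad\text{and}\qquad\sum_i\iota(2d|\Gamma_i|)\le\delta N .
\]

\begin{lemma}\label{lem:peierls}
For $0\le k<n^{d-1}$ we have $\P(\cA_k^c)\le2Ne^{-ck}$.
\end{lemma}

\begin{proof}
Choose a maximal scattered subset $X_i$ of each $\Gamma_i$. Their union is scattered. Each $X_i$ is connected in the graph that joins vertices within distance $3d^9$. This graph has degree at most $\Delta\bydef(6d^9+1)^d$, and $|\Gamma_i|\le\Delta|X_i|$. Note that $\Delta=e^{O(d\log d)}$, so $\alpha$ is smaller than any fixed negative power of $\Delta$ for large $d$. By \eqref{eq:product}, for $s_0>0$ the probability that some $|X_i|\ge s_0$ is at most $N\sum_{s\ge s_0}(e\Delta\alpha)^s\le Ne^{-s_0}$. This handles the first condition.

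For the second, use $e^{\iota(s)/n}-1\le s^2e^s/n$. Expanding $\prod_i\big(1+(e^{\iota(|X_i|)/n}-1)\big)$ and applying \eqref{eq:product} to unions of the sets $X_i$ gives
\[
\E\exp\Big(\frac1n\sum_i\iota(|X_i|)\Big)\le\exp\Big(\frac Nn\sum_{s\ge1}(e\Delta\alpha)^ss^2e^s\Big)\le\exp\big(\sqrt\alpha\,n^{d-1}\big).
\]
Also $\iota(2d|\Gamma_i|)\le(2d\Delta)^2\iota(|X_i|)$ and $\sqrt\alpha\le\frac12\delta(2d\Delta)^{-2}$. By Markov's inequality, the second condition fails with probability at most $e^{-cn^{d-1}}$.
\end{proof}

We must also exclude the possibility that $M$ is far from $\cM$ almost everywhere.

\begin{lemma}\label{lem:LD}
With probability at least $1-e^{-cN}$, either $\|m_x-M_x\|>\delta$ at more than $2\delta N$ vertices, or $|\bigcup_{\tau\in\cM}V_\tau|>\delta N$.
\end{lemma}

\begin{proof}
We have $\mu(\sigma)=\exp(\frac J2\ip\sigma m)/Z(\lambda)$. For $h\in\Sx$, the Gibbs variational inequality with the product measure $F(h)^{\otimes V}$ gives $\log Z(\lambda)\ge N\big(\Psi(h)+\frac J2|F(h)-h|^2\big)$. Hence $Z(\lambda)\ge e^{N\Psi^*}$.

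Rounding coordinates down to multiples of $\delta$ splits $\Sx$ into at most $(q+1)^{1/\delta}$ classes. Fix a representative of each class. Partition $V$ into straight segments with between $d$ and $2d$ vertices. Let $\mathcal H$ be the set of functions $h\colon V\to\Sx$ that are constant on segments and take representative values. Then $|\mathcal H|\le(q+1)^{N/(\delta d)}\le e^{\delta JN}$. By \eqref{eq:lip}, for every $\sigma$ there is $h\in\mathcal H$ with $\|h_x-M_x\|\le2\delta$ for all $x$.

Suppose $\sigma$ satisfies neither alternative of the lemma, and take such an $h$. Then $\sum_x\|m_x-h_x\|\le5\delta N$, and $\|(Ph)_x-h_x\|\le5\delta$ for every $x$. Since $\ip mh=\ip\sigma{Ph}$, we get
\[
|\ip\sigma m-\ip\sigma h|\le5\delta N,\qquad|\ip hh-\ip\sigma h|\le10\delta N.
\]
Thus $\frac12\ip\sigma m\le\ip\sigma h-\frac12\ip hh+8\delta N$. The total weight of all such $\sigma$ assigned to a given $h$ is therefore at most $\exp\big(\sum_x\Psi(h_x)+8\delta JN\big)$.

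At least half of the values $h_x$ are at distance at least $r-2\delta\ge r/2$ from $\cM$. By Lemma~\ref{lem:MF}(ii), $\sum_x\Psi(h_x)\le N\Psi^*-\delta_0JN/2$. Summing over $h$ bounds the failure probability by $\exp((9\delta-\delta_0/2)JN)$.
\end{proof}

Let $\bar\sigma=N^{-1}\sum_x\sigma_x$. We say $\sigma$ has \emph{type} $\tau\in\cM$ if $\|\bar\sigma-\tau\|\le1/500$. A coloring has at most one type.

\begin{lemma}\label{lem:structure}
For $0\le k<n^{d-1}$, the following holds with probability at least $1-4Ne^{-ck}$. Both $\sigma$ and $\sigma'$ have a type, and if they have the same type $\tau$, then every component of $G_\tau$ lies in a member of $\cW_k$.
\end{lemma}

\begin{proof}
Assume that $\cA_k$ holds, and that the conclusion of Lemma~\ref{lem:LD} holds for both copies. In particular $|\Gamma|\le\delta N$.

Call $A\subseteq V$ \emph{fenced} if every edge of $\partial A$ has an endpoint in $\Gamma$. In that case each linked component of $\partial A$ is attached to a single $\Gamma_i$, and the components attached to $\Gamma_i$ have at most $2d|\Gamma_i|$ edges in total. Lemma~\ref{lem:cells} therefore covers $A$ or its complement by cells from $\cW_k$. By \eqref{eq:iso} and the superadditivity of $\iota$, these cells have total size at most $\delta N$. So a fenced set has size at most $\delta N$ or at least $(1-\delta)N$.

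Averaging Lemma~\ref{lem:crowded}(b) over $x$ shows that there are at most $\delta N+|\Gamma|\le2\delta N$ defects. Hence $|\bigcup_\tau V_\tau|>\delta N$. By Lemma~\ref{lem:crowded}(c), every union of sets $V_\tau$ is fenced. If each $V_\tau$ had size at most $\delta N$, adding them one at a time would produce a fenced set of size in $(\delta N,2\delta N]$. Thus $|V_\tau|\ge(1-\delta)N$ for some $\tau$. Since $\bar\sigma$ is the average of $M$, we get $\|\bar\sigma-\tau\|\le r+\delta$, so $\sigma$ has type $\tau$. The same argument applies to $\sigma'$.

Suppose both types are $\tau$. Let $Y=\Gamma\cup\big(V\setminus(V_\tau\cap V'_\tau)\big)$, so that $|Y|\le3\delta N$. A component of $G_\tau$ with a vertex outside $Y$ lies in a ball of radius $d^3$, by Lemma~\ref{lem:leaky}(a). Any other component lies in a connected component $A$ of $Y$. Consider an edge from $y\in A$ to $x\notin A$. Then $x\notin Y$, so $y\in V_\tau\cap V'_\tau$ by Lemma~\ref{lem:crowded}(c), and hence $y\in\Gamma$. Thus $A$ is fenced. Its complement is too large to be covered by the cells, so Lemma~\ref{lem:cells} places $A$ in a single cell from $\cW_k$.
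\end{proof}

\subsection{Proof of Proposition~\ref{prop:key}}

It remains to match the type of $\sigma$ with the phase of $\omega$. Let $\zeta$ be the probability that $\sigma$ has no type. By Lemma~\ref{lem:structure}, $\zeta\le e^{-cn^{d-1}}$. Note that giving fresh uniform colors to a collection of components chosen according to $\omega$ preserves the law $\mu$.

Suppose $\sigma$ has type $\tau_0$ and $\Lambda(\omega)\ge1/20$. Recolor a largest component. With probability at least $2/3$ its color changes, say from $i$ to $j$. The frequencies of $i$, $j$ and any third color then differ pairwise by at least $1/20-2/500$. In a coloring that has a type, two of any three frequencies differ by at most $2/500$. So the new coloring has no type, and this case has probability at most $3\zeta/2$.

Suppose $\sigma$ has type $\tau_i$ for some $i\ge1$, and $\Lambda(\omega)\le1/5$. Recolor all components, one at a time. Each step moves $\bar\sigma$ by at most $1/5<1/3-2/500$, so the type cannot change without passing through a coloring with no type. By symmetry, the final coloring has type $\tau_i$ with conditional probability at most $1/3$. So this case has probability at most $3N\zeta/2$.

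Outside an event of probability $4N\zeta$, then, either $\sigma$ has type $\tau_0$ and $\Lambda(\omega)<1/20$, or it has another type and $\Lambda(\omega)>1/5$. This proves (a).

In (b) we may assume $k\ge k_0(d)$, by enlarging $C$. Up to an additive error $8N\zeta$, we may replace the event $\{\omega,\omega'\in\Omega_\dis\}$ by the event that both types are $\tau_0$. Likewise we may replace $\{\omega,\omega'\in\Omega_\ord\}$ by the event that both types lie in $\{\tau_1,\dots,\tau_q\}$. Permuting the colors of either copy does not change $\omega$ or $\omega'$, so at the cost of a factor $q^2$ we may then take both types to be $\tau_1$. Now (b) follows from Lemma~\ref{lem:structure}, Lemma~\ref{lem:exchange} and \eqref{eq:cells}.

Finally, suppose $J<\frac12\log q$. Then (b) follows from Lemma~\ref{lem:HT}. At $J=\frac12\log q$ we have $\cM=\{\tau_0\}$, so the argument above gives $\phi(\Lambda\ge1/20)\le4N\zeta$. This event is increasing, so the bound also holds for smaller $J$, which proves (a). \qed

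\section{Approximate counting algorithms}\label{sec:count}

Fix $d_0$ so that Proposition~\ref{prop:key} holds for $d\ge d_0$. We first turn that proposition into a mixing statement, and then anneal.

\subsection{Mixing within a phase}

Let $\pi=\phi(\cdot\mid\Omega_\ell)$. Adding an edge at most doubles $\Lambda$, so the dynamics can leave $\Omega_\ell$ only from $\Omega_\midd$. Also $\pi\cP\le\pi$ on $\Omega_\ell$, since $\phi$ is stationary. Hence $\|\pi\cP-\pi\|_{TV}\le\pi(\Omega_\midd)$, and for $n\ge n_0$,
\begin{equation}\label{eq:leak}
\|\pi\cP^s-\pi\|_{TV}\le s\,e^{-cn^{d-1}}/\phi(\Omega_\ell).
\end{equation}

\begin{lemma}\label{lem:mix}
There are $c_*,C_*>0$, depending only on $d$ and $q$, with the following property. Suppose $e^{-c_*n^{d-1}}\le\xi\le1/N$ and $\phi(\Omega_\ell)\ge\xi$, and let $t=\lceil\xi^{-C_*}\rceil$. Then every $g\colon\Omega\to[0,1]$ satisfies
\[
\E_\pi|\cP^tg-\E_\pi g|\le\xi^3.
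\]
\end{lemma}

\begin{proof}
For small $c_*$ the hypothesis forces $n\ge n_0$. Put $f=\cP^tg$. As $\cP$ is an average of orthogonal projections, its spectrum lies in $[0,1]$. So $\cE(f)\le\max_{0\le x\le1}x^{2t}(1-x)\le1/t$. Proposition~\ref{prop:key}(b) gives
\[
\Var_\pi f\le\xi^{-2-C}\big(e^{Ck}/t+e^{-ck}\big).
\]
Take $k$ to be a large constant times $\log(1/\xi)$, and then take $C_*$ large, so that the right side is at most $\xi^6/4$. Finally take $c_*$ so small that $k<n^{d-1}$ and that \eqref{eq:leak} gives $|\E_\pi f-\E_\pi g|\le\xi^3/2$.
\end{proof}

\subsection{Annealing}

Given $\eps$, set
\[
y=qdN/\eps,\qquad\xi=y^{-10},\qquad K=\lceil1/\xi\rceil,\qquad\lambda_\dis=\xi/|E|,\qquad\lambda_\ord=q|E|/\xi .
\]
We have $w_\lambda(\omega)\le\lambda^{|\omega|}w_\lambda(\emptyset)$ and $w_\lambda(\omega)\le(q/\lambda)^{|E\setminus\omega|}w_\lambda(E)$. Hence
\begin{equation}\label{eq:extreme}
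\phi_\lambda(\omega_\dis)\ge e^{-\xi}\ \text{ if }\lambda\le\lambda_\dis,\qquad\phi_\lambda(\omega_\ord)\ge e^{-\xi}\ \text{ if }\lambda\ge\lambda_\ord.
\end{equation}
The main case is
\begin{equation}\label{eq:maincase}
\lambda_\dis\le\lambda\le\lambda_\ord\qquad\text{and}\qquad\xi\ge e^{-c_*n^{d-1}}.
\end{equation}

Let $t$ be as in Lemma~\ref{lem:mix}. An \emph{$\ell$-run} is the following procedure. Put $\lambda_j=\lambda_\ell(\lambda/\lambda_\ell)^{j/K}$ for $0\le j\le K$. Start from $X_0=\omega_\ell$, and obtain $X_j$ from $X_{j-1}$ by $t$ steps of $\cP_{\lambda_j}$. Output $X_K$ and the annealed importance sampling estimate \cite{Neal}
\[
\hat Z_\ell\bydef Y_K\one\{X_K\in\Omega_\ell\},\qquad\text{where }Y_j\bydef w_{\lambda_0}(\omega_\ell)\prod_{i=1}^j(\lambda_i/\lambda_{i-1})^{|X_{i-1}|}.
\]
A run takes time $(N/\eps)^C$. Write $Z_\ell(\lambda)=\sum_{\omega\in\Omega_\ell}w_\lambda(\omega)$.

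\begin{lemma}\label{lem:anneal}
Assume \eqref{eq:maincase}, and let $\ell\in\{\dis,\ord\}$.
\begin{enumerate}[(a)]
\item If $\phi_\lambda(\Omega_\ell)\ge\xi$, the law of $X_K$ is within $2\xi$ of $\phi_\lambda(\cdot\mid\Omega_\ell)$ in total variation.
\item Whatever the value of $\phi_\lambda(\Omega_\ell)$, we have $|\hat Z_\ell-Z_\ell(\lambda)|\le3y^{-2}Z(\lambda)$ with probability at least $1-5y^{-2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose first that $\phi_\lambda(\Omega_\ell)\ge\xi$. As $\Omega_\ord$ is increasing and $\Omega_\dis$ is decreasing, $\phi_{\lambda_j}(\Omega_\ell)\ge\xi$ for all $j$. Put $\pi_j=\phi_{\lambda_j}(\cdot\mid\Omega_\ell)$ and $\Theta=|E|\log(\lambda_\ord/\lambda_\dis)\le y^2$. Then $\pi_{j-1}\le e^{\Theta/K}\pi_j\le3\pi_j$. By Lemma~\ref{lem:mix},
\begin{equation}\label{eq:stage}
\E_{\pi_{j-1}}|\cP_{\lambda_j}^tg-\E_{\pi_j}g|\le3\xi^3\qquad\text{for all }g\colon\Omega\to[0,1].
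\end{equation}
By \eqref{eq:extreme} and induction, the law of $X_j$ is within $\xi+3j\xi^3\le2\xi$ of $\pi_j$. This proves (a).

For $i<j$, the conditional expectation of $|X_j|/|E|$ given $X_i$ has the form $\cP^t_{\lambda_{i+1}}g(X_i)$ with $0\le g\le1$. By \eqref{eq:stage} and the bound on the law of $X_i$, it is within $3\xi$ of a constant in $L^1$. Thus $|\Cov(|X_i|,|X_j|)|\le3\xi|E|^2$. Now
\[
\log(Y_K/Y_0)=\frac{\log(\lambda/\lambda_0)}K\sum_{j=0}^{K-1}|X_j|,
\]
so this variable has variance at most $4\xi\Theta^2\le4y^{-6}$.

The function $s\mapsto\log Z_\ell(e^s)$ is convex, its derivative lies in $[0,|E|]$, and its derivative at $\log\lambda_j$ is $\E_{\pi_j}|\omega|$. Comparing a Riemann sum with an integral, the mean of $\log(Y_K/Y_0)$ is within $2\xi\Theta+\Theta/K\le3y^{-8}$ of $\log(Z_\ell(\lambda)/Z_\ell(\lambda_0))$. Also $e^{-\xi}\le Y_0/Z_\ell(\lambda_0)\le1$. By Chebyshev's inequality and (a), with probability at least $1-5y^{-2}$ we have $X_K\in\Omega_\ell$ and $|\log(Y_K/Z_\ell(\lambda))|\le2y^{-2}$. This gives (b).

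Suppose now that $\phi_\lambda(\Omega_\ell)<\xi$. We claim that $\E[Y_j;X_j=\omega]\le w_{\lambda_j}(\omega)$ for all $j$ and $\omega$. This is clear for $j=0$. The factor in stage $j$ turns $w_{\lambda_{j-1}}$ into $w_{\lambda_j}$, and $\cP_{\lambda_j}$ preserves $w_{\lambda_j}$, so the claim follows by induction. Hence $\E\hat Z_\ell\le Z_\ell(\lambda)<\xi Z(\lambda)$, and Markov's inequality gives (b).
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main} for counting}

If $\xi<e^{-c_*n^{d-1}}$, then $n^{d-1}\le C\log(N/\eps)$. In this case we compute $Z^{\Potts}$ exactly, using the transfer matrix indexed by the colorings of a hyperplane. This takes time $Nq^{O(n^{d-1})}\le(N/\eps)^C$. If $\lambda\notin[\lambda_\dis,\lambda_\ord]$, then by \eqref{eq:extreme} the weight of the appropriate extreme configuration approximates $Z(\lambda)$ well enough.

Otherwise \eqref{eq:maincase} holds, and we perform one run of each kind. By Lemma~\ref{lem:anneal}(b), with probability at least $1-10y^{-2}\ge3/4$ the sum $\hat Z_\dis+\hat Z_\ord$ is within $6y^{-2}Z(\lambda)$ of $Z(\lambda)$. Multiplying by $e^{-\beta|E|}$ gives the required approximation to $Z^{\Potts}$. None of the constants depends on $\beta$. \qed

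\section{Sampling}\label{sec:sample}

The sampler uses the two estimates to choose a phase, and a fresh run to sample within it.

\begin{proof}[Proof of Theorem~\ref{thm:main} for sampling]
If $\xi<e^{-c_*n^{d-1}}$, the transfer matrix lets us sample exactly, one hyperplane at a time. In the other cases we sample an edge set and color its components uniformly. If $\lambda\notin[\lambda_\dis,\lambda_\ord]$, the appropriate extreme configuration will do, by \eqref{eq:extreme}.

Under \eqref{eq:maincase}, compute $\hat Z_\dis$ and $\hat Z_\ord$. Choose $\ell$ with probability proportional to $\hat Z_\ell$, or arbitrarily if both vanish. Output the final state of an independent $\ell$-run. By Lemma~\ref{lem:anneal}(b), the probability of choosing $\ell$ is within $20y^{-2}$ of $\phi(\Omega_\ell)$. Lemma~\ref{lem:anneal}(a) applies to each phase of weight at least $\xi$. The total variation error is therefore at most $20y^{-2}+3\xi<\eps$.
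\end{proof}

To remove the annealing we use monotonicity, as in \cite{GaSt}.

\begin{proof}[Proof of Theorem~\ref{thm:dyn}]
We treat $\ell=\ord$; the other case follows by reversing all comparisons. Put $\pi=\phi_\lambda(\cdot\mid\Omega_\ord)$. Since $\phi_\lambda(\Omega_\ord)\ge\eps>\xi$, \eqref{eq:extreme} gives $\lambda>\lambda_\dis$. If $\lambda\ge\lambda_\ord$, the chain started from $E$ dominates a stationary chain. It then equals $E$ with probability at least $1-\xi$ at each time, and $\pi(E)\ge1-\xi$, so we are done.

Otherwise, take $C$ large enough that $s\ge Kt\ge1/\xi$. Take $c$ small enough that the bound $s\le e^{cn^{d-1}}$ implies \eqref{eq:maincase} and, through \eqref{eq:leak}, that $\|\pi\cP^{s'}-\pi\|_{TV}\le\xi$ for all $s'\le s$.

Run three chains for $Kt$ steps with the same edge choices and uniform variables. The chain $X^-$ follows $\cP_\lambda$ from a sample of $\pi$, the chain $X$ follows $\cP_\lambda$ from $E$, and $X^+$ is an $\ord$-run. Since every $\lambda_j\ge\lambda$, we have $X^-\subseteq X\subseteq X^+$ throughout. At the end, the laws of $X^-$ and $X^+$ are within $\xi$ and $2\xi$ of $\pi$, respectively. Hence
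\[
\P(X\ne X^-)\le\E|X^+|-\E|X^-|\le3\xi|E|.
\]
Continue $X$ and $X^-$ to time $s$; once equal, they stay equal. The law of $X$ at time $s$ is within $3\xi|E|+\xi\le\eps$ of $\pi$.
\end{proof}

\section{Conclusions}

In high dimensions, counting and sampling for the Potts model on the torus are tractable for every number of colors and every temperature. Several questions remain.

\begin{enumerate}
\item We have not computed $d_0$, and the proof would give a very large value. The finitely many pairs left by Corollary~\ref{cor:finite} may include the physically important case $d=q=3$, where comparison with mean-field theory is unlikely to help.
\item Our counting algorithm is randomized. Is there a deterministic one with running time uniform in $\beta$?
\item Gaussian domination uses the spin representation and periodic boundary conditions. We do not treat non-integer $q$, or the subgraphs of $\Z^d$ considered in \cite{BCHPT}.
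\item The exponent in Theorem~\ref{thm:dyn} is large. Can it be lowered to $1+o(1)$ for fixed $\eps$?
\end{enumerate}

\appendix

\section{Gaussian domination on even and odd tori}\label{app:GD}

We follow the reflection argument of \cite{FILS}. For $h\colon V\to\R^q$ let
\[
\Xi(h)=\sum_\sigma\exp\Big(-\frac\beta2\sum_{xy\in E}|(\sigma_x-h_x)-(\sigma_y-h_y)|^2\Big).
\]
Then $\Xi(0)=Z^{\Potts}$, and \eqref{eq:GD} is the inequality $\Xi(g/J)\le\Xi(0)$. The function $\Xi$ is unchanged by adding a constant to $h$, and tends to zero as the gradient of $h$ grows. So it has a maximizer. Choose one that minimizes the number $\nu(h)$ of edges $xy$ with $h_x\ne h_y$, and suppose there is such an edge.

Let $\varrho$ be the coordinate reflection that exchanges its endpoints. It splits $V$ into two halves $V_+$ and $V_-=\varrho V_+$ and a fixed set $V_0$, which is empty for even $n$ and a hyperplane for odd $n$. Each edge between $V_+$ and $V_-$ has the form $\{x,\varrho x\}$. Let $h^\pm$ be the $\varrho$-invariant function that agrees with $h$ on $V_\pm\cup V_0$.

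On each edge between the halves, write $e^{-\beta|z|^2/2}=\E e^{\mathrm i\chi\cdot z}$ with an independent Gaussian vector $\chi$. For fixed values of these vectors and of $\sigma$ on $V_0$, the sum over the remaining colors is a nonnegative factor from the edges within $V_0$, times $\Phi(h^+)\overline{\Phi(h^-)}$, for one and the same function $\Phi$. Cauchy--Schwarz gives $\Xi(h)^2\le\Xi(h^+)\Xi(h^-)$. So $h^+$ and $h^-$ are both maximizers. But $\nu(h^+)+\nu(h^-)<2\nu(h)$, a contradiction. Hence a constant function maximizes $\Xi$.

\section{Proof of Lemma~\ref{lem:MF}}\label{app:MF}

Each assertion of the lemma remains true when $\delta_0$ is decreased. It therefore suffices to cover the pairs $(q,J)$ by finitely many ranges and find a $\delta_0$ for each.

\subsection{The case $J>J_0$}

Here $J_0$ is a sufficiently large absolute constant. Take $a=1$, $r=10^{-3}$, $\rho=1/10$ and $\delta_0=r^2/32$. Put $\tau_0$ in $\cM$ if $J\le3\log q$, and put $\tau_1,\dots,\tau_q$ in $\cM$ if $J\ge\frac32\log q$. Then (iv) holds.

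If $h$ is near $\tau_0\in\cM$, then $q\ge e^{J/3}$ and $\|h\|\le3r$, so $F(h)_j\le e^{3rJ}/q\le e^{-J/4}$ for all $j$. If $h$ is near $\tau_i\in\cM$ with $i\ge1$, then $1-F(h)_i\le qe^{-(1-4r)J}\le e^{-J/4}$. This gives (i). The kernel \eqref{eq:kernel} vanishes when $t_1=t_2$, so in both cases $J\,\E\psi(s,t)\le6Je^{-J/4}$. This gives (iii).

For (ii), evaluating $\Psi$ at $\tau_0$ and $\be_1$ shows $\Psi^*\ge\max\{\log q,J/2\}$. Put $x=\|h\|$. At most $1/\delta_0$ coordinates of $h$ exceed $\delta_0$, so $\sum_je^{Jh_j}\le qe^{\delta_0J}+e^{xJ}/\delta_0$. Since $|h|\ge x$,
\[
\Psi(h)\le\log\frac2{\delta_0}+\max\Big\{\log q+\delta_0J-\frac{Jx^2}2,\ \frac J2-\frac{J(1-x)^2}2\Big\}.
\]
We check that both entries are at most $\Psi^*-3\delta_0J$ when $h$ is at distance at least $r/2$ from $\cM$. For the first entry this is clear if $x\ge r/2$. Otherwise $\|h-\tau_0\|\le x<r/2$, so $\tau_0\notin\cM$ and $\log q<J/3\le\Psi^*-J/6$. For the second entry it is clear if $1-x\ge r/2$. Otherwise $h$ is within distance less than $r/2$ of some $\be_i$, so $J<\frac32\log q$ and $J/2\le\Psi^*-J/6$. For large $J_0$ this proves (ii).

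\subsection{The case $J\le J_0$}

Now $q\le e^{2J_0}$ takes finitely many values. Fix one of them. We use the description of the maximizers of $\Psi$ due to Ellis and Wang \cite[Theorem~2.1]{EW}. With $J_c$ as in \eqref{eq:Jc}, they are $\tau_0$ if $J<J_c$; the vectors $\tau_1,\dots,\tau_q$ if $J>J_c$; and all of these if $J=J_c$. Here $a=a(J)\ge(q-1)/q$ for $J\ge J_c$. Maximizers are critical points, so they satisfy $F(\tau)=\tau$.

We claim that each maximizer $\tau$ has the following two properties.
\begin{enumerate}[(A)]
\item On vectors with coordinate sum zero, the derivative $J(\operatorname{diag}\tau-\tau\tau^{\mathsf T})$ of $F$ at $\tau$ has operator norm less than one for $\|\cdot\|$.
\item If $t\sim\tau\otimes\tau$, then $J\,\E\psi(s,t)<1$ for every $s$ and every kernel $\psi$ of $\tau$.
\end{enumerate}

For $\tau_0$ both quantities equal $J/q\le J_c/q$. This is less than one because $2x\log x<x^2-1$ for $x=q-1>1$.

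Consider $\tau_1=(a,b,\dots,b)$. The derivative sends $z$ to the vector with first coordinate $Jqab\,z_1$ and other coordinates $Jb(z_j-(a-b)z_1)$. As $qa\ge2$, its norm is at most $Jqab$. In (B), the quantity vanishes if $s_1=s_2$. Otherwise, listing the pairs $t$ with $\psi(s,t)>0$ shows that it equals
\[
\gamma_1\bydef J\big(qab+\tfrac34(q-2)b^2\big)\qquad\text{or}\qquad\gamma_2\bydef J\big(\tfrac83ab+2(q-2)b^2\big),
\]
according as color $1$ does or does not occur in $s$. Write $a/b=x^2$, so that $x\ge q-1\ge2$. Then $(q-\frac83)x^2\ge\frac54(q-2)$, which gives $\gamma_2\le\gamma_1$. Both (A) and (B) will thus follow from $\gamma_1<1$.

The fixed point equation gives $J(a-b)=2\log x$, and $b=1/(x^2+q-1)$. Hence
\[
\gamma_1=\frac{2\log x}{x^2-1}\cdot\frac{qx^2+\frac34(q-2)}{x^2+q-1}\le\frac{2x\log x}{x^2-1}\Big(1+\frac{3(x-1)}{4x^2(x+1)}\Big).
\]
The inequality holds because the second fraction increases with $q$, and $q\le x+1$. The first factor on the right equals $\log x/\sinh(\log x)$, and both factors decrease for $x\ge2$. Evaluating at $x=2$ gives $\gamma_1\le\frac{17}{12}\log2<0.99$. This proves the claim.

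Fix $J^*\in[\frac12\log q,J_0]$, and let $\cM$ be the set of maximizers at $J^*$. Choose $\rho\in[1/10,1)$ larger than all the quantities in (B). By (A), for small $r$ the map $F$ sends the closed $r$-ball in $\Sx$ around each $\tau\in\cM$ into a concentric ball of smaller radius. For small $r$ we also have $J^*\E\psi(s,t)<\rho$ when $h,h'$ lie in that ball. At distance at least $r/2$ from $\cM$, the function $\Psi$ is bounded away from $\Psi^*$.

By continuity and compactness, there is $\delta_0>0$ such that (i)--(iii) hold, with these same $\cM$, $r$ and $\rho$, for all $J$ in a neighborhood of $J^*$. Take the neighborhood to have radius at most $1/2$. If it contains $\frac12\log q$, then $J^*<\log q\le J_c$, so $\cM=\{\tau_0\}$, as (iv) requires. Finitely many such neighborhoods cover $[\frac12\log q,J_0]$. \qed

\end{document}
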